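\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fZ}{{\mathfrak Z}}
\newcommand{\uO}{\underline{\Omega}}
\newcommand{\nil}{{\rm nil}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\lto}{\longrightarrow}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gr}{gr}
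\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\cone}{cone}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}
\newtheorem{sit}[defn]{}
\newtheorem{exam}[defn]{Example}

\begin{document}
\title[The graded centre of a complete intersection]{Hochschild cohomology and the graded centre of a complete intersection singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the graded centre of the bounded derived category of a complete intersection singularity defined by complex polynomials, together with the characteristic homomorphism from Hochschild cohomology into it. Hochschild cohomology is the homology of a Koszul complex. Apart from the Auslander--Reiten classes, which occur in a single degree, the centre is the homology of explicit quotients of such a complex by the microlocal $V$-filtration. The singularity need not be isolated or reduced. For isolated hypersurface singularities the answer can be read off from the Milnor algebra.
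\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section*{Introduction}

This note determines the target, the kernel and the cokernel of the characteristic homomorphism for complete intersection singularities.

For a complex space $X$, Buchweitz and Flenner \cite{BF1} constructed the Hochschild cohomology $\HH^\bullet_X(\cO_X)$ and a homomorphism $\chi$ from it to the graded centre $\fZ^\bullet$ of the derived category. Their theorem gives the existence of $\chi$ and leaves open how close it is to an isomorphism. The source of $\chi$ is by now well understood; see \cite{BF2} and, for complete intersections, \cite{BR}. Much less is known about the target. Linckelmann \cite{Li} produced central elements from Auslander--Reiten triangles. Krause and Ye \cite{KY} computed the centre for the dual numbers and for certain hereditary categories, and Bobi\'nski \cite{Bo} did so for derived discrete algebras. Briggs and G\'elinas \cite{BG} described the image of $\chi$ after evaluation at the residue field, and Esentepe \cite{Es} found the functions that annihilate the stable category of a reduced Gorenstein curve. We know of no computation of the centre of the derived category even for $\CC[x]/(x^3)$.

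Let $R=\CC[[x_1,\dots,x_N]]/(f_1,\dots,f_c)$ be a complete intersection of dimension $d$, where the $f_a$ are polynomials. Consider the function $W=\sum u_af_a$ of $n=N+c$ variables. The Hochschild cohomology of $R$ is the homology of the Koszul complex on the partial derivatives of $W$. Our main result, Theorem \ref{main}, says that the graded centre of $D^b(R)$ arises from this complex by two changes. One admits all derivations over $\QQ$, including those of the field $\CC$. And, to compute the $i$-th homology, one divides by Saito's microlocal $V$-filtration, the $i$-th term being reduced modulo the ideal $V^{(n-i)/2}$. The only further central elements are the Auslander--Reiten classes in degree $d$. Under this description $\chi$ is the obvious map.

For an isolated hypersurface singularity $f$ with algebraic coefficients and Milnor algebra $J$, it follows that in degrees $m>d$ the map $\chi$ is
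\[
J/fJ\lto J/(fJ+V^{(N+1)/2})
\quad\text{or}\quad
\ker(f|J)\lto\ker\big(J/V^{N/2}\xrightarrow{\,f\,}J/V^{N/2+1}\big),
\]
according as $m$ is even or odd, followed by the inclusion of a direct summand. Hence $\chi$ is never injective on the bounded derived category of such a singularity. There can also be central elements that come neither from Hochschild cohomology nor from derivations of $\CC$.

The proof starts from the duality between the centre and the universal trace group. We show that every trace is automatically additive on exact triangles of nilpotent endomorphisms. This identifies the trace group, up to Auslander--Reiten classes, with a piece of Bass' group $NK_1$. For matrix factorizations that group is governed by the Du Bois complex, thanks to the work of Corti\~nas, Haesemeyer, Schlichting, Walker and Weibel \cite{CHSW,CHWW}, and Hodge modules translate the outcome into the $V$-filtration. We return from matrix factorizations of $W$ to complexes over $R$ by taking eigenspaces of the discrete group $\CC^\times$.

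The results have the following limits. We compute the centre as a module and do not describe its product. We treat complexes with bounded coherent cohomology, so for the category of all $\cO_X$-modules used in \cite{BF1} we only bound the kernel of $\chi$ from above. In degree $d$ the kernel is subject to further conditions that we do not evaluate; see \ref{degd}. Singularities that are not complete intersections are not covered.

Throughout, DG categories are small and $\QQ$-linear, and are replaced by their categories of perfect modules. We use that $K$-theory and Hochschild homology take exact sequences of such categories to long exact sequences, compatibly with the Dennis trace \cite{BGT}.

\section{Hochschild cohomology and the $V$-filtration}

\subsection{The microlocal $V$-filtration}\label{V}
Let $P=\CC[z_1,\dots,z_n]$, and let $W\in P$ be non-zero with $W(0)=0$. On the graph module $B=\bigoplus_{k\ge0}P\partial_y^k$, the variable $y$ and a derivation $D$ of $P$ act by
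\[
y\cdot g\partial_y^k=Wg\partial_y^k-kg\partial_y^{k-1},\qquad
D\cdot g\partial_y^k=D(g)\partial_y^k-D(W)g\partial_y^{k+1}.
\]
Let $F_kB$ consist of the elements of order at most $k$. Let $V^\gamma B$ be the Kashiwara--Malgrange filtration, indexed so that $\partial_yy-\gamma$ is nilpotent on $\gr_V^\gamma B$.

This filtration is unique. Therefore it is defined over any subfield that contains the coefficients of $W$. It is also stable under each derivation $D$ of that subfield, since $V^\gamma B+DV^\gamma B$ satisfies the same axioms. In particular, if $W$ is spread out over a smooth $\QQ$-variety, the filtration of the total space induces that of $W$.

For $k\ge0$ and $\gamma\le1$, the coefficients of $\partial_y^k$ in the elements of $F_kV^\gamma B$ form an ideal $V^{k+\gamma}=V_W^{k+\gamma}$ of $P$ that depends only on $k+\gamma$. These ideals are Saito's \emph{microlocal $V$-filtration}; see \cite{Sa1} and \cite[1.3]{Sa2}. They do not change when $W$ is multiplied by a non-zero constant, and they have the following properties.
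\begin{enumerate}[(V1)]
\item $V^\alpha=P$ for $\alpha\le0$.
\item $W\cdot V^\alpha$ and $D(W)\cdot V^\alpha$ lie in $V^{\alpha+1}$ for all $D\in\Der_\QQ(P)$.
\item Near the origin, $V^\alpha_{W+v^2}=\bigoplus_{a\ge0}v^aV_W^{\alpha-a-1/2}$ for a new variable $v$.
\end{enumerate}
The last one is a case of the Thom--Sebastiani theorem of Maxim, Saito and Sch\"urmann \cite[Theorem 2.2]{MSS}.

We write $\Omega^q=\Omega^q_{P/\QQ}$ for the absolute differential forms and $\Theta_q=\bigwedge^q\Der_\CC(P)$ for the $\CC$-linear polyvector fields. Contraction with $dW$ makes $\Theta_\bullet$ a Koszul complex.

\subsection{Hochschild cohomology of a complete intersection}\label{HH}
Let $Q$ be the local ring of $\CC[x_1,\dots,x_N]$ at the origin. Let $f_1,\dots,f_c$, with $c\ge1$, be polynomials that form a regular sequence in its maximal ideal. Put $R_0=Q/(f)$, let $R$ be its completion, and set $d=N-c$.

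Resolve $R_0$ by the Koszul algebra $\Lambda=Q[e_1,\dots,e_c]$. The decomposition theorem of \cite{BF2} identifies $\HH^\bullet(R_0)$ with the cohomology of
\begin{equation}\label{eq:hh}
\Big(\textstyle\bigwedge^\bullet\Der_\CC(Q)\otimes R_0[u_1,\dots,u_c],\ \sum_a u_a\iota_{df_a}\Big),
\end{equation}
where $u_a$ is dual to $de_a$. It also shows that $\chi$ is contraction with the exponential of the Atiyah class. Signs that depend only on the bidegree are absorbed into this identification.

\begin{lem}\label{action}
Let $E$ be a graded free $Q$-module with a chosen basis, and $\delta$ an endomorphism of degree $1$. Assume $\delta^2=\sum f_au_a$, where the $u_a$ are operators of degree $2$ that have constant matrices and commute with each other and with $\delta$. Then a cycle $\xi$ of \eqref{eq:hh} acts on the complex $E\otimes_QR_0$ as
\[
\langle\xi,\exp A_x\rangle,\qquad A_x=\textstyle\sum_\nu(\partial\delta/\partial x_\nu)\,dx_\nu .
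\]
\end{lem}

\begin{proof}
The complex is quasiisomorphic to the DG $\Lambda$-module $\Lambda\otimes_QE$ with differential $\partial_\Lambda+\delta-\sum e_au_a$. For the connection that kills the basis, the Atiyah cocycle is, up to signs, the sum of the commuting terms $A_x$ and $\sum u_a\,de_a$. Contraction with the exponential of the second term substitutes the operators $u_a$ for the variables $u_a$.
\end{proof}

Now take $P=\CC[x,u]$, $n=N+c$ and $W=\sum u_af_a$, and put $S=\CC[[x]][u]$. Reducing modulo $(f)$ and killing the $\partial/\partial u_a$ is a quasiisomorphism from $\Theta_\bullet\otimes_PQ[u]$ to \eqref{eq:hh}. Thus $\HH^m(R):=\HH^m(R_0)\otimes_{R_0} R$, the completed stalk of the Hochschild cohomology sheaf of \cite{BF1}, is
\begin{equation}\label{eq:hh2}
\HH^m(R)=\bigoplus_iH_i(\Theta_\bullet\otimes_PS)^m .
\end{equation}
The upper index refers to the grading in which $u_a$ has degree $2$, $\partial/\partial u_a$ has degree $-1$, and $\partial/\partial x_\nu$ has degree $1$. Derivations of $\CC$ will also have degree $1$.

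\subsection{The main result}

\begin{defn}
For $\gamma\in\frac12\ZZ$, let $K(\gamma)$ be the complex with terms
\[
K_q(\gamma)=\Hom_P\big(\Omega^q,\ S/V^{\gamma-q}S\big)
\]
and with contraction by $dW$ as differential.
\end{defn}

This is well defined by (V2), and there is an evident morphism of complexes $\Theta_\bullet\otimes_PS\to K(\gamma)$. Write $D^b(R)$ for the bounded derived category of finite $R$-modules. Let $\cC\subseteq D^b(R)$ consist of the perfect complexes with cohomology of finite length.

\begin{theorem}\label{main}
For every $m\in\ZZ$ there is an exact sequence of $\CC[[x]]$-modules
\[
0\lto\fZ^m_{AR}\lto\fZ^m(D^b(R))\xrightarrow{\ \pi\ }\bigoplus_{i=0}^{n-1}H_i\big(K(\tfrac{n+i}2)\big)^m\lto0 .
\]
Here $\fZ^m_{AR}=0$ for $m\ne d$, while $\fZ^d_{AR}$ is a product of copies of $\CC$, one for each indecomposable object of $\cC$ up to shift. On the $i$-th summand of \eqref{eq:hh2}, the map $\pi\circ\chi$ is induced by $\Theta_\bullet\otimes_PS\to K(\frac{n+i}2)$.
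\end{theorem}

The proof is completed in Section \ref{sec:proof}. We first record the consequence for complex spaces. Its hypothesis holds, by finite determinacy, for isolated complete intersection singularities.

\begin{cor}\label{stein}
Let $X$ be a Stein space of pure dimension $d$ whose germs are isomorphic to complete intersections defined by polynomials, and let $m\neq d$. A class $\xi\in\HH^m_X(\cO_X)$ acts trivially on $D^b_{coh}(X)$ if and only if, at every point, each of its components $\xi_i$ in \eqref{eq:hh2} maps to zero in $H_i(K(\frac{n+i}2))$. If the local equations have algebraic coefficients, this means that $\xi_i$ is represented by a polyvector field with coefficients in $V^{(n-i)/2}$.
\end{cor}

\begin{proof}
For $M\in D^b_{coh}(X)$, Theorem B shows that an element of $\Ext^m_X(M,M)$ is determined by its completed stalks. So the condition is sufficient by \ref{main}. It is necessary because the objects of $\cC$ are complexes on $X$ supported at a point, and they detect central elements by \ref{restrict} below. For algebraic coefficients, the $\CC$-linear polyvector fields form a direct summand of $K(\gamma)$, which gives the last statement.
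\end{proof}

\section{The graded centre and $K$-theory}

In this section $\cC$ denotes an arbitrary DG category. Morphisms are taken in its homotopy category.

\subsection{Traces}
Let $T_j(\cC)$ be the quotient of $\bigoplus_M\End^{-j}(M)$ by the graded commutators of pairs of homogeneous morphisms $M\rightleftarrows M'$. Equivalently, one imposes the relations
\begin{equation}\label{eq:rel}
[ab]=[ba]\ \text{ for $b$ of degree $0$},\qquad[\vp\otimes1_{\QQ[1]}]=-[\vp].
\end{equation}
Let $T_j^\nil(\cC)$ be the subgroup generated by the nilpotent endomorphisms.

\begin{sit}\label{finite}
Call a $\CC$-linear category \emph{finite} if all algebras $A=\End^\bullet(M)$ are finite dimensional, or if the category is $2$-periodic and they are finite dimensional as $\ZZ/2$-graded algebras. In either case there is a graded Wedderburn decomposition $A=A_{ss}\oplus\rad A$. A homogeneous nilpotent $\vp\in A_{ss}$ satisfies $[h,\vp]=\vp$ for some $h$ of degree $0$: take a solution provided by the Jordan form and pass to its component of degree $0$. Hence
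\[
T^\nil_\bullet(\cC)=\varinjlim\,\rad A/[A,\rad A],\qquad
T_\bullet(\cC)/T_\bullet^\nil(\cC)=\varinjlim\, A_{ss}/[A_{ss},A_{ss}],
\]
the limits being taken along inclusions of direct summands. In the non-periodic case, the last group lies in degree $0$, and the indecomposable objects up to shift index a basis of it.
\end{sit}

\begin{sit}\label{dual}
Let $\cC$ be finite, and let $\tau:T_{-d}(\cC)\to\CC$ be a \emph{non-degenerate trace}, meaning that $\tau(ab)$ is a perfect pairing on morphisms of complementary degrees. Every linear form on $\End^{d-m}(M)$ is then $\tau(z_M\,\cdot\,)$ for a unique $z_M\in\End^m(M)$. A family of such forms kills the graded commutators exactly when $z$ is central. Therefore
\[
\fZ^m(\cC)\cong\Hom_\CC(T_{m-d}(\cC),\CC).
\]
\end{sit}

\subsection{Nilpotent endomorphisms}
Fix $j\in\ZZ$. Let $\QQ\langle t\rangle$ be the free associative algebra on a generator of degree $j$, and put $\cC\langle t\rangle=\cC\otimes\QQ\langle t\rangle$. Let $NK_q(\cC;t)$ be the kernel of the map $K_q(\cC\langle t\rangle)\to K_q(\cC)$ given by $t=0$. Let $\Nil(\cC)$ be the DG category of pairs $(M,\vp)$ with $\vp$ closed of degree $-j$ and nilpotent up to homotopy. As a thick category it is generated by the pairs $(M,0)$.

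\begin{sit}\label{BHS}
We use the fundamental theorem of $K$-theory in the following form.
\begin{enumerate}[(1)]
\item The assignment $(M,\vp)\mapsto[1-t\vp]$ is an isomorphism
\[
K_0(\Nil\cC)/K_0(\cC)\cong NK_1(\cC;t).
\]
\item For a variable $\beta$ of degree $2$ there is a natural decomposition
\[
K_1(\cC[\beta^{\pm1}])=K_1(\cC)\oplus\{\beta\}K_0(\cC)\oplus NK_1(\cC;\beta)\oplus NK_1(\cC;\beta^{-1}).
\]
Here $\{\beta\}$ is the loop formed by the isomorphism $\beta$ and a fixed path from $\QQ$ to $\QQ[2]$ in $K(\QQ)$.
\end{enumerate}
See \cite{KK} for a general twisted version. The classical proof applies when the projective line is replaced by the Kronecker quiver with arrows of degrees $0$ and $j$. Its representations in $\cC$ have $K$-theory $K(\cC)^2$. Inverting one arrow, the other, or both, yields $\cC\langle t\rangle$, $\cC\langle t^{-1}\rangle$ and $\cC\langle t^{\pm1}\rangle$. The kernel of the first localization is $\Nil(\cC)$, and it is orthogonal to the kernel of the second. The localization sequences then give (1) and (2).
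\end{sit}

Traces need not be additive on exact triangles. The following lemma shows that for nilpotent endomorphisms they are.

\begin{lem}\label{additive}
The assignment $(M,\vp)\mapsto[\vp]$ defines a homomorphism $K_0(\Nil\cC)\to T_j(\cC)$.
\end{lem}

\begin{proof}
Write $F=[-j]$ and view $\vp$ as a map $M\to FM$. Then $F(M,\vp)=(FM,F\vp)$ is an exact functor on $\Nil(\cC)$, and the maps $\vp$ form a natural transformation $\nu:\mathrm{id}\to F$ there. It vanishes on the generators, so it is nilpotent on every object. For $A\in\Nil(\cC)$, write $[A]$ for the class of its endomorphism. The first relation in \eqref{eq:rel} reads $[ab]=[F(b)a]$ for $b:M\to M'$ and $a:M'\to FM$. In particular $[FA]=[A]$.

Represent a morphism $g:A\to A'$ of $\Nil(\cC)$ by a map of DG modules that commutes strictly with the endomorphisms. Put $g_1=\nu_{A'}g=F(g)\nu_A$, and consider
\[
\cone(g)\xrightarrow{\ b=(1,\nu_{A'})\ }\cone(g_1)\xrightarrow{\ a=(\nu_A,1)\ }\cone(Fg)=F\cone(g).
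\]
Then $ab$ is the endomorphism of $\cone(g)$, and $F(b)a$ is that of $\cone(g_1)$. So the two cones have the same class. By iteration we may replace $g$ with $\nu^kg:A\to F^kA'$, which is zero in $\Nil(\cC)$ for large $k$. Hence $[\cone g]=[F^kA']+[A[1]]=[A']-[A]$.
\end{proof}

\begin{sit}\label{weights}
Let $\rho$ be the substitution $t\mapsto2t$, and let $\overline{NK}_q(\cC;t)$ be the cokernel of $\rho-2$ on $NK_q(\cC;t)$. If $\psi$ is nilpotent of degree $-wj$, then $q\mapsto[\exp(qt^w\psi)]$ is a homomorphism $\QQ\to NK_1(\cC;t)$, and $\rho$ acts on its image as $2^w$. For $w\ge2$ these classes therefore vanish in $\overline{NK}_1$. Since $1-t\vp=\prod_{w\ge1}\exp(-(t\vp)^w/w)$, the classes with $w\ge1$ generate $NK_1(\cC;t)$. This is the weight decomposition familiar from the action of Witt vectors on $NK$-groups \cite{We}.
\end{sit}

\begin{prop}\label{TNK}
If $\cC$ is finite, then $[1-t\vp]\mapsto[\vp]$ is an isomorphism $\overline{NK}_1(\cC;t)\cong T^\nil_j(\cC)$.
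\end{prop}

\begin{proof}
The map exists and is surjective by \ref{BHS}(1) and \ref{additive}. Let $\ell(\vp)$ be the class of $1-t\vp$, or equally of $\exp(-t\vp)$, in $\overline{NK}_1$. If $\vp$ and $\psi$ lie in a nilpotent graded subalgebra, then
\[
\exp(-t\vp)\exp(-t\psi)=\exp(-t(\vp+\psi))\prod_{w\ge2}\exp(t^w\psi_w)
\]
for finitely many $\psi_w$ in that subalgebra. So $\ell(\vp+\psi)=\ell(\vp)+\ell(\psi)$. The classes $[1-t\vp]$ satisfy the relations \eqref{eq:rel} already in $K_1$. By \ref{finite}, the restriction of $\ell$ to the radicals is thus a section $T^\nil_j(\cC)\to\overline{NK}_1(\cC;t)$.

It remains to see that this section is surjective. Write a nilpotent endomorphism as $\vp=\vp_{ss}+\vp'$ with $\vp'\in\rad A$. The algebra generated by $\vp_{ss}$ and $\rad A$ is nilpotent, so $\ell(\vp)=\ell(\vp_{ss})+\ell(\vp')$. If $[h,\vp_{ss}]=\vp_{ss}$, then $2^h$ conjugates $\vp_{ss}$ into $2\vp_{ss}$. Hence $\ell(\vp_{ss})=0$.
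\end{proof}

\subsection{Forgetting the grading}

\begin{prop}\label{invariants}
Let $\cC$ be finite, not periodic, and defined over a subfield of $\CC$ of finite transcendence degree. Let $\mu\in\CC^\times$ act on $\cC[\beta^{\pm1}]$ by $\sigma_\mu:\beta\mapsto\mu\beta$. Then
\[
T_j^\nil(\cC)\xrightarrow{\ \cong\ }T_j^\nil(\cC[\beta^{\pm1}])^{\CC^\times}.
\]
\end{prop}

\begin{proof}
Apply \ref{BHS}(2) to $\cC\langle t\rangle$ and use \ref{TNK} for $\cC$ and for $\cC[\beta^{\pm1}]$. This gives a decomposition of $\QQ$-vector spaces
\[
T_j^\nil(\cC[\beta^{\pm1}])=T_j^\nil(\cC)\oplus\{\beta\}\overline{NK}_0(\cC;t)\oplus N_+\oplus N_-,
\]
in which $N_\pm$ is a quotient of $NK_1(\cC\langle t\rangle;\beta^{\pm1})$. The group fixes the first summand and preserves $N_\pm$, and $\sigma_\mu\{\beta\}=\{\beta\}+\{\mu\}$. By \ref{weights}, $N_\pm$ is spanned by eigenvectors of $\sigma_{2^{\pm1}}$ with eigenvalues $2^w$, $w\ge1$. So it has no invariants.

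It remains to show that $z\in\overline{NK}_0(\cC;t)$ vanishes if $\{\mu\}z=0$ in $\overline{NK}_1(\cC;t)$ for all $\mu$. Choose an algebraically closed field $k\subset\CC$ of finite transcendence degree over which $\cC$ and $z$ are defined, and take $\mu$ transcendental over $k$. As $K$-theory commutes with filtered colimits, $\{\mu\}z$ vanishes over a finitely generated $k[\mu^{\pm1}]$-subalgebra of $\CC$. It then vanishes over a finite extension $k'$ of $k(\mu)$. The boundary map at a place of $k'$ above $\mu=0$ sends $\{\mu\}z$ to a non-zero integer multiple of $z$. Hence $z=0$.
\end{proof}

\section{Traces on matrix factorizations}

Here $W\in P$ is arbitrary, as in \ref{V}, and $Y$ is the hypersurface $W=0$.

\subsection{The statement}
Let $\MF(W)$ be the $2$-periodic DG category of matrix factorizations $(E,\delta)$ of $W$ over the local ring $P_0$ of the origin that are contractible on the punctured spectrum. It is finite, and the stabilized residue field generates it \cite{Ta}. By \cite{Bu} there is thus an exact sequence
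\begin{equation}\label{eq:loc}
\Perf_0(Y)\lto D^b_0(Y)\lto\MF(W),
\end{equation}
where the index denotes support at the origin. A cycle $\xi$ of $\Theta_\bullet\otimes P_0$ acts on $(E,\delta)$ by
\[
\xi_E=\langle\xi,\exp A\rangle,\qquad A=\textstyle\sum_\nu(\partial\delta/\partial z_\nu)\,dz_\nu.
\]
Since $[\delta,\exp A]=dW\cdot\exp A$, this is a closed endomorphism, and it is null-homotopic if $\xi$ is a boundary.

\begin{defn}\label{defC}
Let $\cE=H^n_0(P)$, with its residue map $\Res:\cE\to\CC$, and let $\cE_\alpha\subseteq\cE$ be the annihilator of $V^\alpha$. For $\gamma\in\frac12\ZZ$ and a new symbol $\eps$, let $C(\gamma)$ be the complex with terms
\[
C^q(\gamma)=\textstyle\bigwedge^q(\Omega^1\oplus P\eps)\otimes_P\cE_{\gamma-q}
\]
and with multiplication by $dW+W\eps$ as differential.

A \emph{symmetry} is a pair $(g,\lambda)$ of a linear substitution $g$ and $\lambda\in\CC^\times$ with $g(W)=\lambda^2W$. It acts on $T_j(\MF(W))$ by sending $(E,\delta,\vp)$ to $(E,\lambda^{-1}g(\delta),g(\vp))$. It acts on $C^q(\gamma)$ as $\lambda^{2(\gamma-q)}g$, where $g(\eps)=\eps-2\,d\lambda/\lambda$.
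\end{defn}

\begin{theorem}\label{MF}
For each $j$ there are a non-degenerate trace $\tau$ on $\MF(W)$, of the parity of $n$, and a $P$-linear isomorphism
\[
\kappa:T^\nil_j(\MF(W))\xrightarrow{\ \cong\ }\bigoplus_{i\equiv n+j\ (2)}H^i\big(C(\tfrac{n+i}2)\big)
\]
with the following properties.
\begin{enumerate}[\quad\rm(1)]
\item A symmetry commutes with $\kappa$ and multiplies $\tau$ by $\lambda^n/\det g$.
\item $\tau(\xi_E\vp)=\Res\langle\xi,\kappa[\vp]\rangle$ for all nilpotent $\vp\in\End^{-j}(E)$ and all cycles $\xi\in\Theta_i\otimes P_0$ with $i\equiv n+j$. Here $\xi$ is taken to kill the multiples of $\eps$.
\end{enumerate}
\end{theorem}

\subsection{The Du Bois complex}
Assume in this subsection that $W$ is reduced. Let $L^p$ be the $p$-th derived exterior power of the cotangent complex of $Y$ over $\QQ$. Explicitly,
\[
L^p=\big(\cO_Y\xrightarrow{dW}\Omega^1\otimes\cO_Y\xrightarrow{dW}\cdots\xrightarrow{dW}\Omega^p\otimes\cO_Y\big),
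\]
placed in degrees $-p,\dots,0$. The Hochschild complex of $Y$ over $\QQ$ is $\bH=\bigoplus_pL^p[p]$. Its cdh-sheafification is $\bH^{cdh}=\bigoplus_p\uO^p[p]$, where $\uO^p$ is the Du Bois complex formed with absolute differentials. Let $\Phi^p$ be the fibre of $L^p\to\uO^p$. The next result is the computation of $NK$ in \cite{CHWW}, taken with supports.

\begin{prop}\label{cdh}
There is a $P$-linear isomorphism
\[
T_0^\nil(\MF(W))\cong\bigoplus_pH_0^{p+1}(\Phi^p)
\]
that commutes with symmetries. Its composite with the map to $H_0^1(\bH)=\HH_{-1}(\Perf_0Y)$ sends $[\vp]$ to $\pm\partial\tr(\vp)$. Here $\tr$ is the trace to Hochschild homology, and $\partial$ is the boundary map of \eqref{eq:loc}.
\end{prop}

\begin{proof}
Let $t$ have degree $0$. By d\'evissage, $NK_0$ and $NK_1$ vanish for $D_0^b(Y)$. So $NK_1(\MF(W))\cong NK_0(\Perf_0Y)$.

The fibre of the Chern character $K\to HN$ to negative cyclic homology over $\QQ$ satisfies cdh-descent \cite[Theorem 4.6]{CHSW}. Hence so does the fibre of $NK\to NHN$. As $NK$ vanishes on smooth schemes, its cdh-sheafification is zero. Therefore $NK$ is the fibre of the map from $NHN$ to its cdh-sheafification. The reduced mixed complex of $\QQ[t]$ is free, because $d:t\QQ[t]\to\Omega^1_{\QQ[t]}$ is bijective. So the map to Hochschild homology, followed by the K\"unneth projection, is an equivalence $NHN\simeq\bH[1]\otimes_\QQ\Omega^1_{\QQ[t]}$. Applying this to $Y$ and to $Y\setminus0$ gives
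\[
NK_0(\Perf_0Y)\cong\bigoplus_pH_0^{p+1}(\Phi^p)\otimes_\QQ\Omega^1_{\QQ[t]} .
\]
The cokernel of $\rho-2$ is the coefficient of $dt$, and \ref{TNK} yields the isomorphism. It is natural for automorphisms of $(Y,0)$. It is $P$-linear because, for $a\in P$, the substitution $t\mapsto at$ acts as multiplication by $a$ both on $T_0^\nil$ and on the coefficient of $dt$. Finally, the coefficient of $dt$ in the Dennis trace of $1-t\vp$ is $-\tr(\vp)$.
\end{proof}

\begin{prop}\label{hodge}
There are $P$-linear isomorphisms $H_0^{p+1}(\Phi^p)\cong H^{i}(C(p+1))$, where $i=2p+2-n$, that commute with symmetries. If $i\le p$ and a cycle $\xi\in\Theta_i\otimes P_0$ is viewed as a morphism $L^p\to\cO_Y[p-i]$, then the induced map
\[
H_0^{p+1}(\Phi^p)\lto H_0^{n-1}(\cO_Y)\subseteq\cE
\]
is contraction with $\xi$, up to a non-zero factor that depends only on $n$ and $i$.
\end{prop}

\begin{proof}
Write $\CC$ as a filtered union of smooth $\QQ$-algebras $\cO(\Sigma)$ that contain the coefficients of $W$, with smooth transition maps. Then $\Phi^p$ is the colimit of the corresponding complexes for the hypersurfaces $W=0$ in the smooth varieties $Z=\mathbb A^n\times\Sigma$. We first work on such a $Z$. All maps below are defined over $\QQ$, so their properties may be checked over $\CC$.

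The module $\cM=\cO_Z[W^{-1}]/\cO_Z$ carries the Hodge filtration $F$, which is contained in the pole order filtration $G_k=W^{-k-1}\cO_Z/\cO_Z$. For either filtration, form the graded Spencer complex $\Sp$, with $\bigwedge^q\Der(\cO_Z)\otimes\gr_{p-q}\cM$ in degree $p-q$. Put $\mathbb D=R\mathcal Hom_Z(-,\cO_Z)[1]$. Inspection shows $\mathbb DL^p\cong\Sp^G$, with factorials as normalizing constants. By results of Steenbrink and Saito one has $\mathbb D\uO^p\cong\Sp^F$; see \cite[\S2]{MOPW}. Indeed, for a log resolution $\varpi$ with boundary $D$, both sides are the cone of
\[
\textstyle\bigwedge^p\Der(\cO_Z)\lto R\varpi_*\Omega^{\dim Z-p}(\log D)\otimes\omega_Z^{-1}.
\]
Both identifications respect the connecting maps to $\bigwedge^p\Der(\cO_Z)[1]$. So the dual of $\Sp^F\to\Sp^G$ is a morphism $L^p\to\uO^p$ under $\Omega^p_Z$. It must be the canonical one, since $L^p$ lies in degrees $\le0$, $\uO^p$ lies in degrees $\ge0$, and $\Omega^p_Z$ surjects onto $\mathcal H^0(L^p)$. Thus
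\[
\mathbb D\Phi^p\cong\cone(\Sp^F\to\Sp^G).
\]
For each of the two morphisms whose cones we took, the negative $\Ext$ groups from source to target vanish. So no choice of homotopy is involved. With a functorial resolution, the isomorphism therefore commutes with smooth pullbacks, and in particular with automorphisms.

Next, $B/yB\cong\cM$ by $g\partial_y^k\mapsto k!\,g/W^{k+1}$. Under this map $G_k$ is the image of $F_kB$, and $F_k\cM$ is the image of $F_kV^1B$; see \cite[2.1]{Sa2} or \cite[Theorem 1.4]{CDMO}. Multiplication by $y$ preserves the order, and it is injective on $\gr_V^\gamma B$ for $\gamma\neq0$. Hence $yB\cap F_kV^1B=yF_kV^0B$. For $k\ge0$, the map $\gr^F_k\cM\to\gr^G_k\cM$ is consequently resolved by the inclusion
\[
(V^k\xrightarrow{\,W\,}V^{k+1})\subseteq(\cO_Z\xrightarrow{\,W\,}\cO_Z),
\]
on which a vector field $\theta$ acts through $-\theta(W)$. For $k<0$ the quotient is zero by (V1). So $\mathbb D\Phi^p$ is the Koszul complex on $W$ and its derivatives whose $q$-th term has coefficients in $\cO_Z/V^{p+1-q}$ and sits in degree $p-q$.

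Local duality over $P$ and passage to the colimit now give
\[
R\Gamma_0\Phi^p\simeq C(p+1)[p+1-n].
\]
The last resolution is the only step that uses the equation $W$ rather than $Y$. Replacing $W$ by $\mu W$ rescales $\gr_k\cM$ by $\mu^{k+1}$ and replaces $dW$ by $\mu(dW+W\,d\mu/\mu)$. This accounts for the action of symmetries in \ref{defC}. The assertion on $\xi$ holds because $\mathbb DL^p\to\mathbb D\Phi^p$ is the quotient map on these Koszul complexes.
\end{proof}

\subsection{Proof of Theorem \ref{MF}}

\begin{sit}[Adding a square]
We use Kn\"orrer's functor $E\mapsto E\otimes(v,v)$ from $\MF(W)$ to $\MF(W+v^2)$; see \cite{Kn}. Every object is a direct summand of one in its image. The functor tensors morphism spaces with $\CC[\vartheta]/(\vartheta^2-1)$, where $\vartheta$ is odd. This algebra is semisimple, and its quotient by graded commutators is $\CC\vartheta$. By \ref{finite}, the map $\vp\mapsto\vp\otimes\vartheta$ therefore identifies the groups $T$, and also the groups $T^\nil$, with a change of parity. It takes non-degenerate traces to non-degenerate traces, and $\xi_{E\otimes(v,v)}=\xi_E\otimes1$.

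By (V3), the module $\cE_\alpha$ for $W+v^2$ is $\bigoplus_{a\ge0}v^{-a-1}\cE_{\alpha-a-1/2}$. The new differential is $dW+W\eps+v\,\omega$, where $\omega=2dv+v\eps$ may replace $dv$ as a basis element. Multiplication by $v\,\omega$ maps the terms with $a\ge1$ and without $\omega$ isomorphically onto the terms with $\omega$. Hence the inclusion
\[
v^{-1}C_W(\gamma-\tfrac12)\subseteq C_{W+v^2}(\gamma)
\]
is a quasiisomorphism. Both identifications commute with a symmetry when it is extended by $v\mapsto\lambda v$.

After adding two or three squares we may thus assume that $j=0$, that $W$ is reduced and that $n\ge3$. We then need (2) only for $i\le n-2$. Define $\kappa$ by \ref{cdh} and \ref{hodge}.
\end{sit}

\begin{sit}[The trace]
Let $U$ be the punctured spectrum of $\cO_{Y,0}$. Let $M$ be the maximal Cohen--Macaulay module attached to $E$; it is locally free on $U$. We take for $\tau$ Auslander's trace
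\[
\Ext^{n-2}_Y(M,M)\lto H^{n-2}(U,\mathcal End\,M)\xrightarrow{\Tr}H^{n-2}(U,\cO_Y)=H_0^{n-1}(\cO_Y)\subseteq\cE\xrightarrow{\Res}\CC .
\]
The first map is injective because $M$ has depth $n-1$. By local duality, its target is the Matlis dual of $\End(M)$ under the trace form. So $\tau$ is non-degenerate. Under a symmetry, rescaling the differential of the periodic resolution contributes the factor $\lambda^{n-2}$, the inclusion into $\cE$ contributes $\lambda^2$, and the residue contributes $1/\det g$. This proves (1).
\end{sit}

\begin{sit}[The pairing]
Let $\cD\subseteq D^b(\cO_{Y,0})$ consist of the complexes that are perfect on $U$. It is generated by the perfect complexes together with $D^b_0(Y)$. Any morphism from a perfect complex to an object of $D^b_0(Y)$ factors through $\Perf_0(Y)$, as one sees by tensoring with a Koszul complex. By Gorenstein duality the same holds in the other direction. Hence
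\[
\cD/\Perf_0(Y)\simeq\Perf(U)\times\MF(W).
\]
The trace of $\vp\in\End^\bullet(M)$ lifts to the Hochschild homology of $\cD$. So its two boundaries cancel:
\[
\partial\tr_{\MF(W)}(\vp)=-\partial\tr_U(\vp).
\]
In particular $\tau$ factors through the Hochschild homology of $\MF(W)$, and so it kills graded commutators.

Now put $p=\frac{n+i}2-1$, so that $i\le p$. The cycle $\xi$ defines $\eta:L^p[p]\to\cO_Y[n-2]$, a class in $\HH^{n-2}(\cO_{Y,0})$. Lemma \ref{action}, applied to the periodic resolution of $M$, gives $\chi(\eta)_M=\pm\xi_E$. On $U$ one has $\eta(\tr\vp)=\Tr(\chi(\eta)_M\vp)$, because the trace of a perfect complex is natural in the coefficient bimodule. Therefore
\[
\tau(\xi_E\vp)=\pm\Res\eta(\partial\tr_{\MF(W)}\vp).
\]
By \ref{cdh} and \ref{hodge}, this is (2) after rescaling each component of $\kappa$ by a constant. \qed
\end{sit}

\section{The centre of a complete intersection}\label{sec:proof}

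We return to the notation of \ref{HH} and \ref{main}. The category $\cC$ is the same for $R_0$ and for $R$.

\subsection{Reduction to matrix factorizations}

\begin{lem}\label{restrict}
Restriction is an isomorphism $\fZ^\bullet(D^b(R))\cong\fZ^\bullet(\cC)$.
\end{lem}

\begin{proof}
For $M\in D^b(R)$, the local cohomology complex $R\Gamma_0M$ is the homotopy colimit of a sequence $(M_s)$ in $\cC$. One obtains such a sequence from Koszul complexes and truncations of a free resolution. Thus $\Hom(-,M)=\varinjlim\Hom(-,M_s)$ on $\cC$. Any $M'\in D^b(R)$ is derived complete, and the groups $\Ext^q(M_s,M')$ have finite length. So
\[
\Hom(M,M')=\Hom(R\Gamma_0M,M')=\varprojlim\Hom(M_s,M').
\]
Hence $M\mapsto\Hom(-,M)|_\cC$ is fully faithful. A central element of $\cC$ acts on all these functors, so it extends uniquely to $D^b(R)$.
\end{proof}

\begin{sit}\label{koszul}
We recall the Koszul duality between complexes over $R_0$ and factorizations of $W$; compare \cite{Is}. A \emph{graded factorization} is a finite graded free $Q[u]$-module $E$ with an endomorphism $\delta$ of degree $1$ such that $\delta^2=W$. Then $\Psi E=E\otimes_QR_0$ is a complex of $R_0$-modules.

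Consider $E_0=Q[u]\otimes\bigwedge(e_1,\dots,e_c)$ with $\delta=\sum(u_ae_a+f_a\,\partial/\partial e_a)$. As $(u,f)$ is a regular sequence, the cohomology of its endomorphism complex is $R_0$. Moreover $\Psi E_0$ is homotopy equivalent to a shift of $R_0$. So $\Psi$ is fully faithful on the thick subcategory generated by $E_0$.

Let $E_1$ be the tensor product of $E_0$ with the Koszul complex on $x_1,\dots,x_N$. Then $\Psi E_1$ generates $\cC$. On the other hand, $E_1$ is the stabilized residue field, so it generates $\MF(W)$ once its grading is read modulo $2$. Therefore
\[
\MF(W)\simeq\cC[\beta^{\pm1}].
\]
Let $g_\lambda$ be the symmetry given by $u\mapsto\lambda^2u$ and $\lambda$. It takes a graded factorization to an isomorphic one, and multiplies an endomorphism of degree $q$ by $\lambda^q$. Evaluating on $E_1$, we see that $g_\lambda$ acts on $T_j(\MF(W))$ as $\lambda^{-j}\sigma_{\lambda^{-2}}$. Thus \ref{invariants} becomes
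\begin{equation}\label{eq:eigen}
T_j^\nil(\cC)=\{z\in T_j^\nil(\MF(W))\ :\ g_\lambda z=\lambda^{-j}z\ \text{ for all }\lambda\in\CC^\times\}.
\end{equation}
\end{sit}

\begin{lem}\label{compare}
For a cycle $\xi$ of $\Theta_\bullet\otimes_PQ[u]$ and a graded factorization $E$, one has $\Psi(\xi_E)=\chi(\xi)_{\Psi E}$.
\end{lem}

\begin{proof}
Write $A=A_x+A_u$ according to the two sets of variables. By \ref{action}, we must show that $\langle\xi,e^{A}\rangle$ and $\langle\xi,e^{A_x}\rangle$ are homotopic on $\Psi E$. We work in the algebra of $R_0$-linear operators on $\Psi E$, with the odd variables $dx_\nu$ and $du_a$ adjoined. Put $\mathbf d(h)=[\delta,h]-dW\cdot h$. For every $h$, the operator $\langle\xi,\mathbf d h\rangle$ is null-homotopic, where the coefficients of $\xi$ act from the left.

Let $\nabla=-\sum(\partial/\partial u_a)\,du_a$ and $H=\sum du_a\,df_a$. Modulo $(f)$ one has
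\[
[\delta,A_x]=dW,\qquad[\delta,A_u]=0,\qquad[\delta,\nabla]=A_u,\qquad[\nabla,dW]=-H .
\]
Put $A_s=A_x+sA_u$ and $h_s=\int_0^1e^{rA_s}\nabla e^{(1-r)A_s}\,dr$. These relations give
\[
\mathbf d(h_s)=\Big(\frac{\partial}{\partial s}+\frac H2\Big)e^{A_s},
\qquad\text{so}\qquad
e^{H/2}e^{A}-e^{A_x}=\mathbf d\int_0^1e^{sH/2}h_s\,ds .
\]
On $\Theta_\bullet$, contraction with $H$ is, up to sign, the commutator of the differential with $\sum(\partial/\partial u_a)\,\iota_{du_a}$. So it takes cycles to boundaries, and the factor $e^{H/2}$ may be dropped.
\end{proof}

\subsection{Proof of the main result}
Define a \emph{weight} on $C^q(\gamma)$ by counting $2$ for each $u_a$ and each $du_a$, and adding $2(\gamma-q)$. The differential preserves it. Let $\overline C(\gamma)$ be the quotient of $C(\gamma)$ by the multiples of $\eps$, so that $\overline C{}^q(\gamma)=\Omega^q\otimes\cE_{\gamma-q}$.

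\begin{lem}\label{eigen}
The subspace of $H^i(C(\gamma))$ on which every $g_\lambda$ acts as $\lambda^w$ maps isomorphically onto the part of weight $w$ in $H^i(\overline C(\gamma))$.
\end{lem}

\begin{proof}
Let $\iota$ be the contraction with $\iota(du_a)=u_a$ and $\iota(\eps)=-1$ that kills the $dx_\nu$ and the differentials of constants. As $\iota(dW+W\eps)=0$, it is a morphism $C(\gamma)\to C(\gamma-1)[-1]$. On elements of weight $w$,
\[
g_\lambda=\lambda^w\Big(1+2\,\frac{d\lambda}\lambda\wedge\iota\Big).
\]
Let $z$ lie in the eigenspace. Taking $\lambda=2$ shows that $z$ has weight $w$. So $d\lambda\wedge\iota z=0$ for all $\lambda$. A cocycle representing $z$ involves the differentials of only finitely many constants. Choose a derivation $D$ of $\CC$ that kills these constants and the coefficients of $W$, and a $\lambda$ with $D\lambda\ne0$. Contraction with $D$ anticommutes with the differential, and it gives $\iota z=0$. Hence the eigenspace is the kernel of $\iota$ on the cohomology of weight $w$.

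Finally, $C(\gamma)$ is the direct sum of the subcomplexes $\ker\iota\cong\overline C(\gamma)$ and $\eps\wedge C(\gamma-1)$. On the second one, $\iota$ has the left inverse $-\eps\wedge$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $j=m-d$, and take $\tau$ and $\kappa$ from \ref{MF}. The symmetry $g_\lambda$ multiplies $\tau$ by $\lambda^{n-2c}=\lambda^d$. So $\tau$ restricts to a non-degenerate trace on $\cC$ that is concentrated in degree $d$. By \ref{restrict} and \ref{dual},
\[
\fZ^m(D^b(R))\cong\Hom_\CC(T_j(\cC),\CC).
\]
Let $\pi$ be restriction to $T_j^\nil(\cC)$. It is surjective, and by \ref{finite} its kernel is as described.

By \eqref{eq:eigen}, \ref{MF} and \ref{eigen}, the group $T_j^\nil(\cC)$ is the part of weight $d-m$ in
\[
\bigoplus_{i\equiv m\ (2)}H^i\big(\overline C(\tfrac{n+i}2)\big).
\]
The residue pairing makes $S/V^\alpha S$ the graded dual of $\cE_\alpha$, and so it makes $K(\gamma)$ the graded dual of $\overline C(\gamma)$. An element of degree $m$ in $K_i(\frac{n+i}2)$ has weight $m-i$ in the variables $u$, and the socle of $\cE$ has weight $-2c$. Such an element therefore pairs with the weight
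\[
-(m-i)-2c+(n-i)=d-m .
\]
This identifies the dual of $T_j^\nil(\cC)$ with the stated sum. The terms with $i\not\equiv m$ vanish by parity, and those with $i\ge n$ vanish by (V1). The identification is dual to a $Q$-linear map of torsion modules, so it is $\CC[[x]]$-linear.

For a class $\xi\in\HH^m(R_0)$, the description of $\pi\chi(\xi)$ follows from \ref{compare} and \ref{MF}(2). It extends to $\HH^m(R)$ by linearity.
\end{proof}

\begin{rem}\label{degd}
On an indecomposable $M\in\cC$, an element of $\fZ^d_{AR}$ is a multiple of the connecting morphism $M\to M[d]$ of the Auslander--Reiten triangle, as in \cite{Li}. For $\xi\in\HH^d(R)$, the proof shows that $\chi(\xi)=0$ if and only if $\pi\chi(\xi)=0$ and $\tau(\chi(\xi)_M)=0$ for all $M\in\cC$. The latter conditions involve the local Chern characters of the objects of $\cC$, whose span we do not determine.
\end{rem}

\section{Isolated hypersurface singularities}

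\subsection{The centre in terms of the Milnor algebra}
Let $c=1$, and let $f$ have algebraic coefficients and an isolated critical point at the origin. Let $J$ be its Milnor algebra, and put $J_\alpha=J/V_f^\alpha J$. The jumps of this filtration are the spectral numbers of $f$. They lie in $(0,N)$ and are symmetric about $N/2$; see \cite[\S1]{JKSY}. For $m>d$, the module $\HH^m(R)$ is $J/fJ$ if $m$ is even, and $\ker(f|J)$ if $m$ is odd. Put $\mathfrak D^s=\Hom_\CC(\Omega^s_{\CC/\QQ},\CC)$.

\begin{theorem}\label{isolated}
For $m>d$, the module $\fZ^m(D^b(R))$ is isomorphic to
\[
\bigoplus_{s\equiv m\ (2)}\mathfrak D^s\otimes J_{\frac{N+1-s}2}/(f)\ \oplus
\bigoplus_{s\not\equiv m\ (2)}\mathfrak D^s\otimes\ker\Big(J_{\frac{N-s}2}\xrightarrow{\,f\,}J_{\frac{N-s}2+1}\Big),
\]
and $\chi$ is the natural map to the summand with $s=0$. Its kernel is the image of $V^{(N+1)/2}J$ for even $m$, and $\ker(f|J)\cap V^{N/2}J$ for odd $m$. The latter is never zero.
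\end{theorem}

\begin{proof}
By \cite[Theorem 3.3]{CDMO}, the map $gu^k\partial_y^k\mapsto g\partial_y^k$ identifies the $V$-filtration on the part of degree zero of the microlocal graph module of $uf$ with that on the graph module of $f$. Taking leading coefficients gives
\[
gu^k\in V^\alpha_{uf}\iff g\in V_f^\alpha\qquad\text{for }k\ge\alpha-1.
\]
Put $\gamma=\frac{N+1+i}2$. For $m\ge d$, this range covers all terms of the homogeneous summand of $K(\gamma)$ that computes $H_i(K(\gamma))^m$. That summand is therefore the Koszul complex on $f$ and its derivatives, with coefficients in $\CC[[x]]/V_f^{\gamma-q}$ in degree $q$.

The module $\bigoplus_\alpha\gr^\alpha_V\CC[[x]]$ is the associated graded of the vanishing cycle Hodge module of $f$ \cite[(5)]{Sa2}, which is supported at a point. So it is free over the polynomial ring on the symbols of the $\partial f/\partial x_\nu$. Hence the Koszul complex on the partial derivatives, with coefficients in $\CC[[x]]/V_f^{\alpha-q}$ in degree $q$, resolves $J_\alpha$. The derivations of $\CC$ kill $f$. Our complex is thus quasiisomorphic to the sum over $s$ of the complexes
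\[
\mathfrak D^s\otimes\big(J_{\gamma-s-1}\xrightarrow{\,f\,}J_{\gamma-s}\big),
\]
placed in degrees $s+1$ and $s$. Now \ref{main} gives the formula and the kernels. The last non-zero step of the filtration on $J$ lies in $V^{N/2}J$ by the symmetry of the spectrum, and $f$ kills it by (V2).
\end{proof}

\subsection{Examples}

\begin{exam}
Let $R=\CC[x]/(x^r)$ with $r\ge2$. The class of $x^a$ in $J=\CC[x]/(x^{r-1})$ has order $(a+1)/r$. So $\chi$ is bijective in even positive degrees. In odd positive degrees the centre is
\[
\big(\CC\oplus\Der_\QQ\CC\big)\otimes\CC[x]/(x^{\lceil r/2\rceil-1}).
\]
The derivation $x^a\,d/dx$, with $a\ge1$, acts trivially on $D^b(R)$ exactly when $2a\ge r$. For $r=2$ the odd part vanishes, in agreement with the result of Krause and Ye \cite{KY}.
\end{exam}

\begin{exam}
For a simple singularity, all spectral numbers lie strictly between $\frac{N-1}2$ and $\frac{N+1}2$. Hence only $s=0$ contributes in even degrees $m>d$, and $\chi$ is bijective there.
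\end{exam}

\begin{exam}
Let $f=x_1^r+x_2^r+x_3^r+(x_1x_2x_3)^{r-2}$ with $r\ge6$. The spectral numbers range from $3/r$ to $3-3/r$. By Euler's relation, $f$ spans the socle of $J$, so it lies in $V^{5/2}J$. Thus $1$ belongs to the kernel of $f:J_{3/2}\to J_{5/2}$. But both $\ker(f|J)$ and $V^{3/2}J$ lie in the maximal ideal. In every odd degree $m\ge3$, the map $\chi$ therefore fails to be surjective even onto the summand with $s=0$.
\end{exam}

\end{document}
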